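\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\br}{\operatorname{br}}

\begin{document}

\title{Robust Equilibria with Many Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which equilibria of a generic finite supermodular game are robust to incomplete information in the sense of Kajii and Morris. With two actions per player, robustness is known to be generically equivalent to maximizing a monotone potential. We show that this equivalence fails with four actions: an open set of games has a robust equilibrium that no monotone or generalized potential can single out. For any number of players and actions, we show that robustness is instead equivalent to the infeasibility of two finite linear systems. Monotone potentials remain necessary with three actions or with diminishing returns. The same construction characterizes the outcomes that an information designer can induce in the smallest equilibrium. It combines rare states that decide a player's choice with signals that hide the order in which players move.
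\end{abstract}

\maketitle

\section{Introduction}

Applied game theory usually treats payoffs as common knowledge. The electronic mail game \cite{Rub} shows that this simplification can matter: a very unlikely event can start a chain of inferences that overturns a strict equilibrium. Kajii and Morris \cite{KM} therefore call an equilibrium \emph{robust} if it survives, approximately, in every incomplete information game whose players are very likely to know that their payoffs are the original ones. Deciding which equilibria pass this test is a basic problem of the theory.

The main tool has been the potential function. Morris and Ui \cite{MU} showed that a generalized potential, and in supermodular games a monotone potential, is sufficient for robustness. Necessity is much less well understood. Oyama and Takahashi \cite{OT} established it for generic supermodular games with two actions per player. The characterization of information design under adversarial equilibrium selection by Morris, Oyama and Takahashi \cite{MOT} has the same restriction. To our knowledge, both problems have remained open for supermodular games with more actions, as has the necessity of generalized potentials.

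This paper answers these questions with four results. The first is negative: potentials are not necessary, even in three-player supermodular games in which only one player has more than two actions. The second supplies the correct condition. In a generic supermodular game, an equilibrium is robust exactly when there is no \emph{contagion} from it, meaning a lottery over monotone sequences of moves that each mover is willing to follow. The third identifies payoff structures under which this condition reduces to a monotone potential. The fourth extends the information design characterization to any finite number of actions.

One step of our construction resembles an idea about individual choice. Chambers, Masatlioglu, Natenzon and Raymond \cite{CMNR} point out that a Bayesian's choice depends on a stake-weighted average, whereas frequencies and confidence do not, so a very unlikely state can decide what is chosen. They also isolate the \emph{aligned shift}, which moves probability, within a state, toward a signal that leads to the best choice in that state. We use similar shifts to obtain any desired choice at any signal. The probability required is proportional to the distance between the signal's posterior and the posterior we would like it to have. An exact requirement on beliefs thus becomes an approximate one.

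This matters because the exact requirement cannot be met. To turn a contagion into an information structure, one tells each player the dates of her own moves and must hide where they fall among the moves of the others. With two actions she moves once, and a random starting date nearly hides her position. With more actions she also sees the gaps between her dates, and a long gap suggests that others move inside it. Ramsey's theorem yields dates whose gaps are almost uninformative. Rare states absorb the remaining error.

Section \ref{sec:main} gives the definitions and the negative result. Section \ref{sec:char} proves the characterization, and Section \ref{sec:payoff} relates it to potentials. Section \ref{sec:design} treats information design. Section \ref{sec:con} discusses the limits of the results. The appendix proves one lemma.

\section{Literature Review}

Sufficient conditions for robustness include $\mathbf p$-dominance and uniqueness of correlated equilibrium \cite{KM}, potentials \cite{Ui}, generalized and monotone potentials \cite{MU}, and iterated potentials \cite{OTer}. The closest work to ours is \cite{OT} and \cite{MOT}. Our main condition extends the \emph{sequential obedience} of \cite{MOT}, which strengthens the obedience condition of Bergemann and Morris \cite{BM}. We follow those two papers in reading the condition off a best-reply process and in obtaining a potential by duality. What is new is the construction for players who move several times, and the finding that the inequalities must then be conditioned on a player's entire sequence of moves.

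Gossner and Veiel \cite{GV} study rationalizable outcome distributions in general finite games and describe them by a polyhedron. Our Proposition \ref{prop:design} is related to their work, and gives explicit inequalities for the smallest equilibrium of a supermodular game.

Two of our lemmas adapt known ideas. Increasing random sequences whose subsequences are nearly indistinguishable were constructed by Jakobsen, S{\o}rensen and Conitzer \cite{JSC} to time extensive-form games, and by Gravin, Sun and Tang \cite{GST} for online algorithms. The use of Ramsey's theorem to strip numbers of everything but their order goes back at least to Moran, Snir and Manber \cite{MSM}. Lemma \ref{lem:meet} is a discrete version of the translation argument for global games of Frankel, Morris and Pauzner \cite{FMP}. We prove both lemmas in full.

\section{Understanding Robustness}\label{sec:main}

\subsection{Definitions}

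There are $N$ players. Player $i$ has actions $A_i=\{0,\dots,n_i\}$ and payoff function $g_i:A\to\mathbb R$, where $A=\prod_iA_i$. Profiles are ordered coordinatewise. Throughout, the game is \emph{supermodular}: for $k>\ell$, the difference $g_i(k,a_{-i})-g_i(\ell,a_{-i})$ is nondecreasing in $a_{-i}$. Let $G>0$ bound the absolute value of every such difference, and let $M=\sum_in_i$. For $\eta\in\mathbb R$, the game $g^\eta$ has payoffs $g_i(a)+\eta a_i$.

An \emph{elaboration} of $g$ consists of countable type sets $T_i$, a common prior $P$ on $\prod_iT_i$, and bounded payoffs $u_i(a,t)$. A type $t_i$ is \emph{normal} if it is certain that $u_i(\cdot,t)=g_i$. Other types may have arbitrary payoffs. In an \emph{$\varepsilon$-elaboration}, all players are normal with probability at least $1-\varepsilon$.

\begin{defn}
A distribution $\alpha\in\Delta(A)$ is \emph{robust} if for every $\delta>0$ there is $\varepsilon>0$ such that every $\varepsilon$-elaboration has a Bayesian Nash equilibrium whose action distribution is within $\delta$ of $\alpha$. A profile is robust if the point mass on it is.
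\end{defn}

An \emph{upward path} from $b\in A$ is a finite sequence $\gamma$ of profiles that starts at $b$ and in which each step raises the action of exactly one player, by any amount. The path with no steps is \emph{trivial}. Player $i$'s \emph{plan} $\tau_i(\gamma)$ is the set of actions she takes along $\gamma$, including $b_i$. If she moves to $k$ along $\gamma$, let $a_{-i}(\gamma,k)$ be the opponents' profile at that step, and let
\[
D_i(\gamma,k,\ell)=g_i\bigl(k,a_{-i}(\gamma,k)\bigr)-g_i\bigl(\ell,a_{-i}(\gamma,k)\bigr).
\]

\begin{defn}\label{def:so}
A distribution $\nu$ over upward paths from $b$ is \emph{sequentially obedient} if
\begin{equation}\label{eq:so}
\sum_{\gamma:\ \tau_i(\gamma)=\tau}\nu(\gamma)\,D_i(\gamma,k,\ell)\ \ge\ 0
\end{equation}
for every player $i$, every plan $\tau$, all consecutive elements $j<k$ of $\tau$, and all $\ell$ with $j\le\ell<k$. It is \emph{strictly} so if these inequalities are strict for all plans of positive probability. An \emph{upward contagion} from $b$ is a sequentially obedient distribution over nontrivial upward paths from $b$. Downward paths and contagions are defined by reversing every order.
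\end{defn}

In words, a player who knows only her own plan is willing to make each of its moves, even if she counts only on the moves that precede it. To illustrate, take two players with two actions, where switching to $1$ gains $1-p$ against $1$ and loses $p$ against $0$, with $0<p<1$. If the two possible orders are equally likely, each player expects to gain $\frac12-p$. An upward contagion from $(0,0)$ exists exactly when $p\le\frac12$, that is, when $(1,1)$ is weakly risk dominant.

For a function $v$ on $A$, a belief $\pi\in\Delta(A_{-i})$ and $B\subseteq A_i$, let $\br_v(\pi,B)$ be the set of maximizers of $\E_\pi v(k,a_{-i})$ over $k\in B$.

\begin{defn}[\cite{MU}]
A profile $a^*$ is a \emph{monotone potential maximizer} if it is the unique maximizer of some $v:A\to\mathbb R$ such that, for all $i$ and $\pi$,
\begin{align*}
\min\br_{g_i}(\pi,[a_i^*,n_i])&\le\max\br_v(\pi,[a_i^*,n_i]),\\
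\max\br_{g_i}(\pi,[0,a_i^*])&\ge\min\br_v(\pi,[0,a_i^*]).
\end{align*}
\end{defn}

Morris and Ui prove that a monotone potential maximizer of a supermodular game is robust. Their \emph{generalized potentials} are functions $F$ on $\prod_i\mathcal A_i$, where $\mathcal A_i$ is a family of nonempty sets covering $A_i$. If $F$ has a unique maximizer $X^*$, their theorem says that the correlated equilibria supported on $X^*$ form a robust set. We use only the following consequence of their definition.
\begin{itemize}
\item[(G)] For every $i$ and every belief about the opponents' sets, some $X_i\in\mathcal A_i$ that maximizes the expectation of $F$ contains a best reply in $g$ to the belief that each opponent plays the largest action in her set.
\end{itemize}
A monotone potential $v$ maximized at the profile $0$ gives a function satisfying (G) with maximizer $\{0\}$, namely $F(\prod_i[0,a_i])=v(a)$.

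\subsection{Relation Between Robustness and Potentials}

One might expect potentials to describe robustness for any number of actions. They do not, and the failure does not depend on ties in payoffs.

\begin{proposition}\label{prop:neg}
There is a nonempty open set of supermodular games with $4\times2\times2$ actions in which:
\begin{enumerate}
\item the profile $(0,0,0)$ is robust;
\item the profile $(3,1,1)$ is a strict equilibrium, and it belongs to $X^*$ whenever a function satisfying {\rm(G)} has a unique maximizer $X^*$.
\end{enumerate}
In particular, $(0,0,0)$ is not a monotone potential maximizer, and no generalized potential singles it out.
\end{proposition}

The proof is an example. It uses Proposition \ref{prop:char}(1) below, which says that a profile from which there is no contagion is robust.

\begin{example}\label{ex:main}
Let $A_1=\{0,1,2,3\}$ and $A_2=A_3=\{0,1\}$. Player 1's gains from raising her action by one, to $1$, $2$ and $3$, are
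\[
d_1=2a_2-1,\qquad d_2=a_2-1,\qquad d_3=6a_3-4 .
\]
The other players' gains from switching to $1$ are in Table \ref{tab:ex}. This game $g$ is supermodular.

\begin{table}[h]
\begin{tabular}{lrrrr}
\toprule
 & $a_1=0$ & $a_1=1$ & $a_1=2$ & $a_1=3$\\ \midrule
Player 2 & $-1$ & $-1$ & $1$ & $1$\\
Player 3 & $-3$ & $-1$ & $1$ & $1$\\ \bottomrule
\end{tabular}
\caption{Gains from switching to action 1 in Example \ref{ex:main}.}\label{tab:ex}
\end{table}

\emph{Part 1.} Suppose $\nu$ is an upward contagion from $(0,0,0)$. Let $x$ be the probability that player 1's plan contains $2$, and let $y$ and $z$ be the probabilities of the plans $\{0,1,3\}$ and $\{0,3\}$. Under her remaining plans, players 2 and 3 lose whenever they move.

Consider player 2. When player 1 moves to $2$, inequality \eqref{eq:so} with $\ell=1$ requires $\E d_2\ge0$. So player 2 has surely moved already, for a gain of $-1$. Under the plan $\{0,1,3\}$, the first step requires $\E d_1\ge0$. So player 2 precedes it with probability at least $\frac12$, and his expected gain under this plan is at most $0$. His own inequality therefore gives $x\le z$.

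Consider player 3. A move to $3$ requires $\E d_3\ge0$, so he precedes it with probability at least $\frac23$. His own inequality gives
\[
0\le x+y\left(\tfrac13-\tfrac23\right)+z\left(\tfrac13-2\right)\le-\tfrac13y-\tfrac23z .
\]
Hence $x=y=z=0$. Then players 2 and 3 never move, so $d_1=-1$ and player 1 never moves either. This is a contradiction.

The set of games with a contagion from a given profile is closed. So we can fix $\eta>0$ such that no game near $g^\eta$ has an upward contagion from $(0,0,0)$. There are no nontrivial downward paths from this profile. It is therefore robust in every supermodular game near $g^\eta$.

\emph{Part 2.} In $g^\eta$, the profile $(3,1,1)$ is a strict equilibrium. Let $F$ satisfy (G) and have unique maximizer $X^*$. Introduce five agents. Agent $K_m$, for $m=1,2,3$, chooses a set in $\mathcal A_1$ whose largest element is at least $m$. Agents $Y$ and $Z$ choose sets in $\mathcal A_2$ and $\mathcal A_3$ that contain $1$. Their choices determine two sequences:
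\begin{gather*}
X^*\to(X_1^*,Y,X_3^*)\to(K_1,Y,X_3^*)\to(K_2,Y,X_3^*)\to(K_2,Y,Z),\\
X^*\to(K_1,X_2^*,X_3^*)\to(K_1,X_2^*,Z)\to(K_3,X_2^*,Z)\to(K_3,Y,Z).
\end{gather*}
Pay each agent the total change in $F$ over the steps at which its set is inserted. Take a mixed Nash equilibrium of this finite game.

Each agent maximizes the expectation of $F$ against a belief about the opponents' sets. The largest elements of those sets are stochastically at least as high as in Table \ref{tab:agents}. Against the belief in the table, the action in the last column is strictly better in $g^\eta$ than every lower action. By supermodularity and (G), some set that is optimal in the whole family $\mathcal A_i$ meets the agent's restriction. So the restrictions do not lower any agent's maximal payoff.

\begin{table}[h]
\begin{tabular}{clc}
\toprule
Agent & Lower bound on the opponents' actions & Action\\ \midrule
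$K_1$ & $(a_2,a_3)=(1,0)$ or $(0,0)$, equally likely & $1$\\
$K_2$ & $(a_2,a_3)=(1,0)$ & $2$\\
$K_3$ & $(a_2,a_3)=(0,1)$ & $3$\\
$Y$ & $(a_1,a_3)=(0,0)$ or $(3,1)$, equally likely & $1$\\
$Z$ & $(a_1,a_2)=(2,1)$ or $(1,0)$, equally likely & $1$\\ \bottomrule
\end{tabular}
\caption{The five agents in Example \ref{ex:main}.}\label{tab:agents}
\end{table}

Without restrictions each agent could earn zero. Agents $K_1$, $Y$ and $Z$ could keep the set $X_i^*$, and agents $K_2$ and $K_3$ could imitate the mixed strategy of $K_1$. All five payoffs are thus nonnegative. Adding them,
\[
\E F(K_2,Y,Z)+\E F(K_3,Y,Z)\ge 2F(X^*).
\]
Since $X^*$ is the unique maximizer, $(K_3,Y,Z)=X^*$ almost surely. Hence $(3,1,1)\in X^*$. The argument uses finitely many strict payoff inequalities, so it applies to all supermodular games near $g^\eta$. These include an open set. $\Box$
\end{example}

Intuitively, a potential lets player 1 justify her first step by averaging over the two sequences. An actual type cannot do so. It knows whether it will later stop at $2$ or jump to $3$, and this tells it which sequence it is in. This is why \eqref{eq:so} conditions on the whole plan.

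\section{Necessary and Sufficient Conditions}\label{sec:char}

We first say which games are generic. Each sequentially obedient distribution over upward paths from the lowest profile has a set of endpoints with positive probability. Let $\mathcal U(g)$ be the collection of all these sets. Define $\mathcal D(g)$ in the same way from downward paths that start at the highest profile. As $\eta$ increases, $\mathcal U(g^\eta)$ grows and $\mathcal D(g^\eta)$ shrinks.

\begin{defn}
The game $g$ is \emph{generic} if $\mathcal U(g^\eta)$ and $\mathcal D(g^\eta)$ are constant for $\eta$ near $0$.
\end{defn}

Both collections have finitely many possible values. So for every $g$, the game $g^\eta$ is generic for all but finitely many $\eta$. The set of nongeneric games is semialgebraic, and by Fubini's theorem it has measure zero.

\begin{proposition}\label{prop:char}
Let $g$ be a finite supermodular game.
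\begin{enumerate}
\item If there is no upward or downward contagion from $a^*$, then $a^*$ is robust.
\item If $g$ is generic and $\alpha$ is robust, then $\alpha$ is the point mass on a profile from which there is no upward or downward contagion.
\end{enumerate}
\end{proposition}

\subsection{From Types to Paths}\label{sec:process}

The \emph{upward process} from $b$ in an elaboration runs as follows. Every type of player $i$ starts at $b_i$, and the players take turns in cyclic order. On player $i$'s turn, each of her normal types switches to its smallest best reply, among the actions at least $b_i$, to the opponents' current strategies. Her other types switch to $n_i$. The process has two properties.
\begin{itemize}
\item[(P1)] By supermodularity and induction, actions only rise, so they converge. By bounded convergence, the limit action of a normal type is a best reply to the limit strategies among the actions at least $b_i$.
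\item[(P2)] Each type profile $t$ traces an upward path $\gamma(t)$, in which player $i$'s plan depends only on $t_i$. If a normal type $t_i$ moves from $j$ to $k$ and $j\le\ell<k$, then $\E[D_i(\gamma(t),k,\ell)\mid t_i]>0$.
\end{itemize}
The inequality in (P2) holds because $k$ is the smallest best reply at that turn, when the opponents play $a_{-i}(\gamma(t),k)$. The downward process is symmetric.

\begin{proof}[Proof of Proposition \ref{prop:char}(1)]
Fix an $\varepsilon$-elaboration. Let $\sigma^+$ and $\sigma^-$ be the limits of the upward and downward processes from $a^*$. Summing (P2) over the types with a given plan shows that the law of $\gamma(t)$ violates each inequality \eqref{eq:so} by at most $G\varepsilon$.

There is no upward contagion. By compactness there is $\kappa>0$, depending only on $g$, such that every distribution over nontrivial upward paths violates some inequality by at least $\kappa$. The trivial path enters no inequality. Hence $P(\sigma^+(t)\ne a^*)\le G\varepsilon/\kappa$. A bound of the same form holds for $\sigma^-$.

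Now restrict each type $t_i$ to the actions between $\sigma_i^-(t_i)$ and $\sigma_i^+(t_i)$. This does not restrict types that are not normal. The restricted game has a mixed equilibrium $\sigma$, by the Fan--Glicksberg theorem. By (P1), a normal type weakly prefers $\sigma_i^+(t_i)$ to every higher action against $\sigma^+$. By supermodularity, it also does so against $\sigma$. The same holds for $\sigma_i^-(t_i)$ and lower actions. So $\sigma$ is an equilibrium of the unrestricted game, and it plays $a^*$ with probability $1-O(\varepsilon)$.
\end{proof}

\subsection{From Paths to Types}\label{sec:labels}

We next construct dates that reveal almost nothing about their own ranks. Write $\|\cdot\|$ for the $\ell^1$ distance between distributions.

\begin{lemma}\label{lem:ramsey}
For every $M$ and $\varepsilon>0$ there are random positive integers $X_1<\dots<X_M$, with finite support, such that
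\[
\|\operatorname{law}(X_S)-\operatorname{law}(X_{S'})\|\le\varepsilon
\]
for all $S,S'\subseteq\{1,\dots,M\}$ of equal size. Here $X_S=(X_r)_{r\in S}$.
\end{lemma}

\begin{proof}
Let $K$ be the number of pairs $(S,S')$. Consider the following zero-sum game. The minimizer chooses $x_1<\dots<x_M$ in $\{1,\dots,n\}$. For each pair, the maximizer chooses a function $\varphi_{S,S'}$ from the $|S|$-element subsets of $\{1,\dots,n\}$ to $[-1,1]$. The payoff is
\[
\sum_{S,S'}\bigl(\varphi_{S,S'}(x_S)-\varphi_{S,S'}(x_{S'})\bigr).
\]
Against a random $X$, the maximizer's best payoff is the sum of the $K$ distances in the statement. His strategy set is convex and the payoff is linear in his strategy. By the minimax theorem, it suffices to show that the minimizer can hold any fixed $\varphi$ to $\varepsilon$.

Divide $[-1,1]$ into intervals of length at most $\varepsilon/K$. Color each subset of size at most $M$ by the intervals containing its values under all the functions defined on it. The number of colors does not depend on $n$. Apply Ramsey's theorem once for each size. For $n$ large, independently of $\varphi$, there is an $M$-element set in which subsets of equal size have the same color. Choosing it makes each term at most $\varepsilon/K$.
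\end{proof}

Let $\nu$ be the law of a finitely valued random variable $\omega$ that determines an upward path $\gamma$ from the lowest profile. Draw $X$ independently from Lemma \ref{lem:ramsey}. The path has at most $M$ steps. Give its $r$th step the \emph{date} $X_r$. Player $i$'s \emph{dated type} $t_i$ consists of her plan $\tau$ and the dates of her own steps. Let $P$ be the joint law, and define the error of a type by
\[
e(t_i)=\sum_\omega\bigl|P(\omega,t_i)-P(t_i)\,\nu(\omega\mid\tau_i=\tau)\bigr| .
\]

\begin{lemma}\label{lem:error}
For each player $i$, $\sum_{t_i}e(t_i)\le2\varepsilon$.
\end{lemma}

\begin{proof}
Given $\omega$, player $i$'s dates are distributed as $X_S$, where $S$ is the set of positions of her steps. This law is within $\varepsilon$ of the law of $(X_1,\dots,X_{|\tau|-1})$, which depends only on $\tau$. So $P(\omega,t_i)$ is within $\varepsilon$ of a law $\tilde P(\omega,t_i)=\tilde P(t_i)\nu(\omega\mid\tau_i=\tau)$. The marginals $P(t_i)$ and $\tilde P(t_i)$ are then also within $\varepsilon$. The triangle inequality completes the proof.
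\end{proof}

Most types therefore hold nearly the beliefs that appear in \eqref{eq:so}. The next lemma lets rare payoffs decide the choices of the rest.

\begin{lemma}\label{lem:seed}
Let $\nu$ be a strictly sequentially obedient distribution over upward paths from the lowest profile, and let $\alpha$ be robust. Then, for every $b\in A$,
\[
\alpha\{a:a\ge b\}\ \ge\ \nu\{\gamma:\gamma\text{ ends at }b\}.
\]
\end{lemma}

\begin{proof}
Choose $\rho>0$ such that $\E_\nu[D_i(\gamma,k,\ell)\mid\tau_i=\tau]\ge\rho$ in every inequality \eqref{eq:so} whose plan has positive probability. Form the dated types with $\omega=\gamma$. Make $t_i$ normal if $Ge(t_i)<\rho P(t_i)$. A normal type then has
\begin{equation}\label{eq:strict}
\E[D_i(\gamma,k,\ell)\mid t_i]>0
\end{equation}
for each of its steps $j\to k$ and each $\ell$ with $j\le\ell<k$. Give every other type the payoff $a_i$, so that its highest action is strictly dominant. By Lemma \ref{lem:error}, this is a $(2NG\varepsilon/\rho)$-elaboration.

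We claim that, in every equilibrium, a type whose plan contains $k$ plays at least $k$ with probability one. This is clear if $k=0$ or the type is not normal. Otherwise we use induction on the date of its step $j\to k$. The type plays at least $j$, because either $j=0$ or the step to $j$ has an earlier date. In every realization $(\gamma,X)$ consistent with $t_i$, the opponents' preceding steps also have earlier dates. So the opponents play at least $a_{-i}(\gamma,k)$. By supermodularity and \eqref{eq:strict}, every $\ell$ with $j\le\ell<k$ is strictly worse than $k$. This proves the claim.

Every equilibrium thus plays at least the endpoint of $\gamma$. Letting $\varepsilon\to0$ gives the result.
\end{proof}

\subsection{Necessity}

Lemma \ref{lem:seed} concerns paths from the lowest profile, whereas a robust profile may be interior. The following lemma, proved in the appendix, connects the two.

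\begin{lemma}\label{lem:meet}
Every finite supermodular game has a profile $c$ with $\{c\}\in\mathcal U(g)\cap\mathcal D(g)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:char}(2)]
Since $g$ is generic, $\mathcal U(g)=\mathcal U(g^{-\eta})$ for some $\eta>0$. A distribution that is sequentially obedient in $g^{-\eta}$ is strictly so in $g$. Lemma \ref{lem:seed} therefore applies to every member of $\mathcal U(g)$. Symmetrically, its downward version applies to every member of $\mathcal D(g)$.

Take $c$ from Lemma \ref{lem:meet}. Then $\alpha\{a\ge c\}=1$ and $\alpha\{a\le c\}=1$, so $\alpha$ is the point mass on $c$.

Suppose there is an upward contagion from $c$. Draw a path from the lowest profile to $c$ according to a sequentially obedient distribution. Follow it with an independent path drawn from the contagion. Player $i$'s combined plan splits at $c_i$ into her two separate plans. By independence, conditioning on one of them does not affect the inequalities for the other. So the combined distribution is sequentially obedient, and some member of $\mathcal U(g)$ contains a profile $b\ge c$ with $b\ne c$. Lemma \ref{lem:seed} gives $\alpha\{a\ge b\}>0$, a contradiction. Downward contagions are excluded in the same way.
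\end{proof}

\section{Sufficient Conditions on Payoff Structure}\label{sec:payoff}

Example \ref{ex:main} needs a player with two plans that share one step and differ elsewhere. We now restrict payoffs so that this cannot matter. Player $i$ has \emph{diminishing returns} if $g_i(k+1,a_{-i})-g_i(k,a_{-i})$ is nonincreasing in $k$ for every $a_{-i}$.

\begin{proposition}\label{prop:mp}
Let $g$ be a generic supermodular game in which every player has diminishing returns or at most three actions. Then a profile is robust if and only if it is a monotone potential maximizer.
\end{proposition}

\begin{proof}
Sufficiency is the theorem of Morris and Ui. Suppose $a^*$ is robust, so that there is no contagion from it. Call an upward path from $a^*$ \emph{admissible} if players with diminishing returns move only by one action at a time. The \emph{pooled} inequalities are
\begin{equation}\label{eq:pooled}
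\sum_{\gamma:\ i\text{ moves from }j\text{ to }k}\nu(\gamma)\,D_i(\gamma,k,\ell)\ge0\qquad(j\le\ell<k).
\end{equation}

We first show that no distribution $\nu$ over nontrivial admissible paths satisfies \eqref{eq:pooled}. Suppose one does. Draw $\gamma^1,\gamma^2,\dots$ independently from $\nu$. Let $b^r$ be the join (the coordinatewise maximum) of the first $r$ endpoints, with $b^0=a^*$. Build a new path by running, for $r=1,2,\dots$, through the profiles of $\gamma^r$ joined with $b^{r-1}$, deleting repetitions. This path is admissible. Almost surely it ends at the join $b\ne a^*$ of all endpoints in the support of $\nu$.

A step $j\to k$ of player $i$ in $\gamma^r$ produces the step $\max\{j,b_i^{r-1}\}\to k$ if $b_i^{r-1}<k$, and no step otherwise. At that step the opponents' actions are at least as high as in $\gamma^r$. Since $b^{r-1}$ is independent of $\gamma^r$, supermodularity implies that the law of the new path satisfies \eqref{eq:pooled}.

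A player with diminishing returns now has a single plan. Any other player has either a single plan or the two plans $\{0,1,2\}$ and $\{0,2\}$, which share no step. So \eqref{eq:pooled} coincides with \eqref{eq:so}, and we have a contagion. This is a contradiction.

By the minimax theorem, there are therefore weights $\lambda_{ijk\ell}\ge0$ with the following property. If a step $j\to k$ of player $i$ is scored as $\sum_{j\le\ell<k}\lambda_{ijk\ell}D_i(\gamma,k,\ell)$, then every nontrivial admissible path has a negative total score. For $a\ge a^*$, let $v^+(a)$ be the largest score of an admissible path from $a^*$ to $a$. Then $v^+(a^*)=0$, and $v^+$ is negative elsewhere. Appending an admissible step $j\to k$ to a best path gives
\[
v^+(k,a_{-i})-v^+(j,a_{-i})\ \ge\ \sum_{j\le\ell<k}\lambda_{ijk\ell}\bigl(g_i(k,a_{-i})-g_i(\ell,a_{-i})\bigr).
\]

Let $\pi$ be supported on profiles $a_{-i}\ge a_{-i}^*$, and let $k=\min\br_{g_i}(\pi,[a_i^*,n_i])$. If player $i$ has diminishing returns, her expected payoff strictly increases up to $k$. We then apply the last display to each unit step up to $k$. Otherwise we apply it to each step $j\to k$. In both cases $\E_\pi v^+(k,\cdot)\ge\E_\pi v^+(j,\cdot)$ for all $j\in[a_i^*,k]$. Hence $\max\br_{v^+}(\pi,[a_i^*,n_i])\ge k$.

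Define $v^-$ symmetrically on the profiles below $a^*$, and set
\[
v(a)=v^+(a\vee a^*)+v^-(a\wedge a^*).
\]
Its unique maximizer is $a^*$. Take any belief $\pi$, and let $\pi'$ be the law of $a_{-i}\vee a_{-i}^*$. On $[a_i^*,n_i]$, the maximizers of $v$ against $\pi$ are those of $v^+$ against $\pi'$. By supermodularity, the smallest best reply in $g$ is no higher against $\pi$ than against $\pi'$. This gives the first inequality required of a monotone potential. The second is symmetric.
\end{proof}

Together with Proposition \ref{prop:neg}, this shows that four is the least number of actions at which monotone potentials cease to be generically necessary.

\section{Information Design}\label{sec:design}

Let payoffs $u_i(a,\theta)$ now depend on a state $\theta$ in a finite set $\Theta$, with a full-support prior $\mu$. The game is supermodular in each state, and $G$ bounds payoff differences in all states. A designer chooses countable signal sets and a distribution of signal profiles in each state. The players then play the smallest equilibrium, which is the limit of the upward process from the lowest profile, with every type best replying \cite{MR}. The \emph{outcome} is the joint law of actions and state.

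Let $\nu$ be a distribution over pairs $(\gamma,\theta)$, where $\gamma$ is an upward path from the lowest profile with endpoint $\hat a(\gamma)$. It is \emph{consistent} if its marginal on $\Theta$ is $\mu$. It is \emph{sequentially obedient} if \eqref{eq:so} holds with $u_i(\cdot,\theta)$ in place of $g_i$ and the sum also taken over $\theta$. It is \emph{stable} if
\begin{equation}\label{eq:stable}
\sum_{\gamma,\theta:\ \tau_i(\gamma)=\tau}\nu(\gamma,\theta)\bigl[u_i(\hat a(\gamma),\theta)-u_i(\ell,\hat a_{-i}(\gamma),\theta)\bigr]\ge0
\end{equation}
for all $i$, $\tau$ and $\ell>\max\tau$.

An \emph{anchor} for action $f$ of player $i$ is a state in which, for every $a_{-i}$, her payoff strictly increases in her own action up to $f$ and strictly decreases after $f$. Anchors may be arbitrarily unlikely.

\begin{proposition}\label{prop:design}~
\begin{enumerate}
\item Suppose every action of every player has an anchor. Then the closure of the set of outcomes consists of the laws of $(\hat a(\gamma),\theta)$ under the consistent, sequentially obedient and stable distributions $\nu$.
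\item Suppose only that each player's highest action has an anchor. Let $V(a,\theta)$ be nondecreasing in $a$. Then the supremum of $\E V$ over outcomes equals the maximum of $\E_\nu V(\hat a(\gamma),\theta)$ over consistent, sequentially obedient $\nu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given any information structure, let $\nu$ be the joint law of the state and the path traced by the upward process. It is consistent. Summing (P2) and (P1) over the types with a given plan shows that it is sequentially obedient and stable. These conditions define a polytope, which is closed. This proves one direction of both parts.

For the converse in part 1, fix such a $\nu$ and $\zeta\in(0,1)$. Form the dated types with $\omega=(\gamma,\theta)$. Begin with the following experiment. In each state, with probability $1-\zeta$, draw $\gamma$ from $\nu(\cdot\mid\theta)$ and send each player her dated type. With probability $\zeta$, send everyone a null signal. Evaluated under the measure $P(\cdot,t_i)$, each of the sums in \eqref{eq:so} and \eqref{eq:stable} that concerns the plan of $t_i$ is at least $-Ge(t_i)$.

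We remove these deficits by shifts of probability. Let $\rho>0$ be a lower bound on the gain from moving one action toward $f$ in an anchor for $f$. For each dated type $t_i$ with plan $\tau$, take an anchor for the action $\max\tau$ of player $i$. Within that state, move ex ante probability
\[
w(t_i)=\frac{Ge(t_i)+\varepsilon P(t_i)}{\rho}
\]
from the null profile to the profile in which $i$ receives $t_i$ and everyone else receives the null signal. By Lemma \ref{lem:error}, the total moved is at most $N(2G+1)\varepsilon/\rho$. This is less than $\zeta\min_\theta\mu(\theta)$ for small $\varepsilon$, so the shifts are feasible.

The shift toward $t_i$ affects no other dated type. It adds at least $\rho w(t_i)$ to each of the sums for $t_i$, whatever the null types play. All those sums become strictly positive.

The induction on dates in Lemma \ref{lem:seed} now shows that every dated type plays at least $\max\tau$ in every equilibrium. For the reverse bound, consider the strategies in which dated types play $\max\tau$ and null types play their highest actions. By the strict form of \eqref{eq:stable}, no type has a best reply to these strategies above its assigned action. By supermodularity, the upward process never exceeds them. So each dated type plays exactly $\max\tau$ in the smallest equilibrium. The outcome is within $2\zeta$ of the law of $(\hat a(\gamma),\theta)$.

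For part 2, make all the shifts for player $i$ in an anchor for $n_i$. The sums in \eqref{eq:so} again become strictly positive. So the smallest equilibrium plays at least $\hat a(\gamma)$ with probability at least $1-\zeta$. Since $V$ is nondecreasing, letting $\zeta\to0$ completes the proof.
\end{proof}

With two actions, the only plans are $\{0\}$ and $\{0,1\}$, and \eqref{eq:so} is the weak form of the sequential obedience condition of \cite{MOT}.

\section{Concluding Remarks}\label{sec:con}

\subsection{Summary}

In a generic finite supermodular game, robustness can be decided by two linear programs, one for each direction of contagion. The same inequalities describe what a designer can achieve in the smallest equilibrium. Potentials capture these inequalities when a player's plan carries no information beyond each of its steps. Otherwise they can miss robust equilibria.

\subsection{Assumptions}

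The necessity half of Proposition \ref{prop:char} is proved only for generic games, and we do not classify the games in the exceptional null set. Its sufficiency half needs no genericity. Part 1 of Proposition \ref{prop:design} assumes anchors for all actions, because a type that is meant to stop at an intermediate action must be held back as well as pushed forward. Part 2 needs only an anchor at the top.

\subsection{Extensions}

The type spaces supplied by Ramsey's theorem are finite but enormous, and we do not know how large they must be. Supermodularity enters in both directions of the characterization, so robustness in general games remains open. Proposition \ref{prop:neg} shows that a solution to that problem cannot rest on generalized potentials alone.

\appendix

\section{Proof of Lemma \ref{lem:meet}}

Fix a large integer $L$, and let $\beta=L^{-3}$. Give each player a type $s\in\mathbb Z$. Type $s$ of player $i$ has payoff $g_i(a)+\beta s\,a_i$. It believes that player $j$'s type is $s-\xi_i+\xi_j$, where the $\xi$'s are independent and uniform on $\{1,\dots,L\}$.

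Run the upward process from the lowest profile and the downward process from the highest, with every type best replying. Properties (P1) and (P2) hold for these payoffs and beliefs. Call the limits $\underline\sigma$ and $\overline\sigma$. By induction, $\underline\sigma\le\overline\sigma$ and both are nondecreasing in $s$. Both equal $0$ for very low $s$ and $n_i$ for very high $s$. For $1\le k\le n_i$, let $x_{ik}$ be the least $s$ with $\underline\sigma_i(s)\ge k$, and let $y_{ik}\le x_{ik}$ be the least $s$ with $\overline\sigma_i(s)\ge k$.

We first bound $\Delta=\max_{i,k}(x_{ik}-y_{ik})$. Take $(i,k)$ attaining the maximum, and write $y=y_{ik}$. Type $y$ has a best reply $k'\ge k$ to $\overline\sigma$. Type $y+\Delta-1$ has a best reply $\ell<k$ to $\underline\sigma$. Consider the expectation of $g_i(k',\cdot)-g_i(\ell,\cdot)$.
\begin{itemize}
\item For type $y$ facing $\overline\sigma$, it is at least $-\beta y(k'-\ell)$.
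\item For type $y+\Delta$ facing $\underline\sigma$, it is no smaller. This follows from supermodularity, since $\underline\sigma_j(s+\Delta)\ge\overline\sigma_j(s)$ for all $j$ and $s$.
\item For type $y+\Delta-1$, it is smaller by at most $2G/L$. Lowering one's type by one has the same effect on beliefs as shifting $\xi_i$ by one, which moves its law by $2/L$ in $\ell^1$.
\end{itemize}
The last type weakly prefers $\ell$ to $k'$, so $\beta(\Delta-1)(k'-\ell)\le2G/L$. Hence $\Delta\le1+2GL^2$.

Remove the $M$ intervals $[y_{ik},x_{ik}]$ from $[-L^{5/2},L^{5/2}]$. For large $L$, what remains contains an interval $W$ of at least $L^{5/2}/(M+1)$ integers. On $W$, both $\underline\sigma$ and $\overline\sigma$ equal a constant profile $c_L$. Also, $|\beta s|\le L^{-1/2}$ on $W$.

Draw $m$ uniformly from the integers with $m+\{1,\dots,L\}\subseteq W$, and give player $i$ the type $m+\xi_i$. Under this prior, every type at distance at least $L$ from the ends of $W$ has exactly the beliefs specified above. The other types have total probability $O(L/|W|)$.

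The upward process traces a random path from the lowest profile to $c_L$. Summing (P2) shows that its law satisfies \eqref{eq:so} for $g$ up to an error of $O(L^{-1/2})$. The same holds for the downward path from the highest profile to $c_L$. Take a sequence $L\to\infty$ along which $c_L$ equals a fixed $c$ and both laws converge. The limits are sequentially obedient and end at $c$ with probability one. Hence $\{c\}\in\mathcal U(g)\cap\mathcal D(g)$. \qed

\end{document}
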